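\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\RP{\mathbb{R}P}
\newcommand\Wh{\mathrm{Wh}}
\newcommand\Cl{\mathrm{Cl}}
\newcommand\In{\mathcal{I}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}

\title{Homeomorphic $h$-cobordant manifolds\\ need not be diffeomorphic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In every dimension $n \geq 5$ we construct closed smooth manifolds which are homeomorphic and smoothly $h$-cobordant but not diffeomorphic. For $n \geq 7$ they can be chosen to be $PL$ homeomorphic. This answers a question of Jahren--Kwasik and Hausmann--Jahren. We also show that the inertia group of a manifold is not an $h$-cobordism invariant.
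\end{abstract}

\section{Introduction}
Let $M$ be a closed, connected, orientable smooth manifold of dimension $n \geq 5$ with fundamental group $\pi$. By the $s$-cobordism theorem, each $\tau \in \Wh(\pi)$ is the torsion of a unique smooth $h$-cobordism $(W; M, M^\tau)$. For $Cat = Diff$, $PL$ or $Top$, the \emph{inertial set} $\In^{Cat}(M)$ consists of those $\tau$ for which $M^\tau$ is $Cat$ isomorphic to $M$. Thus
\begin{equation} \label{incl}
\In^{Diff}(M) \subset \In^{PL}(M) \subset \In^{Top}(M) \subset \Wh(\pi).
\end{equation}
Jahren and Kwasik \cite[Question 5.1]{JK2} and Hausmann and Jahren \cite[Question 4.4]{HJ} asked whether the smooth and topological inertial sets always agree: \emph{if the two ends of a smooth $h$-cobordism are homeomorphic, must they be diffeomorphic?}

We show that the answer is no in every dimension $n \geq 5$. Write $C_m$ for the cyclic group of order $m$, $T^r$ for the $r$-torus, $L^{2d-1}(m)$ for the lens space $L(m;1,\dots,1)$ of dimension $2d-1$ and $\Theta_n$ for the group of homotopy $n$-spheres. We begin with two examples in which the manifolds differ only by a homotopy sphere.

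\begin{Theorem} \label{thm7}
Let $\Sigma$ generate $\Theta_7 \cong \Z/28$. There is a manifold $L'$, smoothly $h$-cobordant to $L(17;1,2,4,8)$, such that $L' \sharp \Sigma$ and $L' \sharp (-\Sigma)$ are smoothly $h$-cobordant and $PL$ homeomorphic but not diffeomorphic.
\end{Theorem}

\begin{Theorem} \label{thm10}
Let $\Sigma$ be the element of order two in $\Theta_{10} \cong \Z/6$. There is a smooth manifold $N$, homotopy equivalent to $L^7(95) \times T^3$, such that $N$ and $N \sharp \Sigma$ are smoothly $h$-cobordant but not diffeomorphic. Moreover, $N$ is smoothly $h$-cobordant to a manifold $N_0$ with an orientation preserving diffeomorphism $N_0 \sharp \Sigma \cong N_0$.
\end{Theorem}

Our main theorems treat the two inclusions between inertial sets in (\ref{incl}) separately.

\begin{Theorem} \label{thmTop}
For all $n \geq 5$ and $s \geq 1$ there are closed orientable smooth $n$-manifolds $N_0, \dots, N_s$ which are pairwise homeomorphic and smoothly $h$-cobordant, but no two of which are $PL$ homeomorphic. In particular, no two are diffeomorphic.
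\end{Theorem}

\begin{Theorem} \label{thmPL}
For every $n \geq 7$ there are two closed orientable smooth $n$-manifolds which are $PL$ homeomorphic and smoothly $h$-cobordant but not diffeomorphic.
\end{Theorem}

All four theorems use the same construction. We take two smoothings of a manifold $M$ which are related by a diffeomorphism $\varphi$, and carry both across an $h$-cobordism to its other end $M'$. The resulting smoothings of $M'$ are smoothly $h$-cobordant. We choose the torsion so that no homeomorphism of $M'$ can play the part of $\varphi$.

\begin{Remark}
The bound $n \geq 7$ in Theorem \ref{thmPL} is sharp, because $PL$ homeomorphic smooth manifolds of dimension at most $6$ are diffeomorphic.
\end{Remark}

\begin{Remark}
In Theorems \ref{thm10} and \ref{thmTop}, and in Theorem \ref{thmPL} for $n \geq 8$, the manifolds can be oriented so that both the homeomorphisms and the $h$-cobordisms respect orientations. Theorem \ref{thm7} relies on reversing an orientation, and we do not know whether the oriented version of Theorem \ref{thmPL} holds for $n = 7$.
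\end{Remark}

After discussing earlier work and two corollaries, we prove Theorems \ref{thm7} and \ref{thm10} in Section \ref{exsec}. The general facts about smoothings and torsion which are used there and later are collected in Section \ref{prelimsec}. Section \ref{proofsec} contains the proofs of Theorems \ref{thmTop} and \ref{thmPL}, and Section \ref{numsec} supplies the ideal classes from which our $h$-cobordisms are built.

\subsection{Inertial sets and inertia groups}
Milnor used Reidemeister torsion to distinguish the ends of $h$-cobordisms \cite[\S 12]{Mi2}, and Farrell and Hsiang \cite{FH} found $h$-cobordant manifolds which are not homeomorphic. The equality $\In^{Diff}(M) = \In^{Top}(M)$ was asserted in \cite{JK1}. In \cite[\S 5]{JK2} its authors withdrew the general claim, posed it as a question and proved it for \emph{strongly} inertial $h$-cobordisms, those for which the natural homotopy equivalence between the ends is homotopic to an isomorphism. Hausmann and Jahren \cite[\S 4]{HJ} note that the two sets agreed in all computed cases. In dimension $4$ the question has a negative answer by work of Donaldson \cite{Do}.

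Closed manifolds of dimension at least $5$ are smoothly $h$-cobordant exactly when their products with $\R$ are diffeomorphic; see \cite{HJ}. So Theorems \ref{thmTop} and \ref{thmPL} give

\begin{Corollary}
The inclusion $\In^{PL}(M) \subset \In^{Top}(M)$ can be strict in every dimension $n \geq 5$, and $\In^{Diff}(M) \subset \In^{PL}(M)$ can be strict in every dimension $n \geq 7$. For every $n \geq 5$ there are homeomorphic, non-diffeomorphic closed $n$-manifolds $M$ and $N$ with $M \times \R$ diffeomorphic to $N \times \R$.
\end{Corollary}

The \emph{inertia group} $I(M) \subset \Theta_n$ of an oriented manifold consists of those $\Sigma$ for which $M \sharp \Sigma$ is orientation preserving diffeomorphic to $M$. Frame \cite{Fr} proved that a subgroup of it, the special inertia group, is an $h$-cobordism invariant for $n \geq 8$. He also gave examples in which the whole of $I(M)$ is invariant.

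\begin{Corollary}
The inertia group is not an $h$-cobordism invariant.
\end{Corollary}

\begin{proof}
In Theorem \ref{thm10} we have $\Sigma \in I(N_0)$ and $\Sigma \notin I(N)$.
\end{proof}

\section{The examples in dimensions $7$ and $10$} \label{exsec}
We use the notation of Section \ref{prelimsec}. In particular $M_\alpha$ is the smoothing of $M$ given by a class $\alpha \in [M, PL/O]$ and $\Delta_\rho$ is Reidemeister torsion.

\begin{proof}[Proof of Theorem \ref{thm7}]
Let $\zeta = e^{2\pi i/17}$ and let $L = S^7/C_{17}$, where the generator $g$ acts on $\C^4$ by ${\rm diag}(\zeta, \zeta^2, \zeta^4, \zeta^8)$. The map
\[ (z_1, z_2, z_3, z_4) \longmapsto (z_2, z_3, z_4, \bar z_1) \]
conjugates $g$ to $g^2$, so it induces an orientation reversing diffeomorphism $\varphi$ of $L$. Let $\rho_j$ be the character with $\rho_j(g) = \zeta^j$. The existence of $\varphi$ shows that $|\Delta_{\rho_1}(L)| = |\Delta_{\rho_2}(L)|$.

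The element $v = g - 1 + g^{-1}$ is a unit of $\Z[C_{17}]$, because its images $1 \in \Z$ and $\zeta^{-1}(1+\zeta^3)/(1+\zeta) \in \Z[\zeta]$ are units. Let $(W; L, L')$ be the $h$-cobordism with torsion $v$. By (\ref{duality}) we have $|\Delta_{\rho_j}(L')| = |\rho_j(v)|^2 |\Delta_{\rho_j}(L)|$. The numbers $\rho_1(v) = 2\cos(2\pi/17) - 1$ and $\rho_2(v) = 2\cos(4\pi/17) - 1$ are positive and distinct, so
\begin{equation} \label{asym}
|\Delta_{\rho_1}(L')| \neq |\Delta_{\rho_2}(L')|.
\end{equation}

We claim that every homeomorphism $f$ of $L'$ preserves orientation. If $f_*(g) = g^a$, then the action of $f$ on $H_7(C_{17})$ shows that $\deg f \equiv a^4$ mod $17$. If $\deg f = -1$, then $a$ generates the subgroup of order $8$ in $(\Z/17)^\times$, and this subgroup contains $2$. So a power of $f$ sends $g$ to $g^2$, which contradicts (\ref{asym}).

Since $\varphi$ reverses orientation, Lemma \ref{transport} shows that $L' \sharp \Sigma$ and $L' \sharp (-\Sigma)$ are smoothly $h$-cobordant and $PL$ homeomorphic. A diffeomorphism between them would be a homeomorphism of $L'$, and so would preserve orientation. The universal cover of $L'$ is $h$-cobordant, hence diffeomorphic, to $S^7$. Passing to universal covers we would obtain $17\Sigma = -17\Sigma$ in $\Z/28$, which is false.
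\end{proof}

For Theorem \ref{thm10} we need the following facts from \cite{To, Ad, KM, Br}. For $7 \leq k \leq 10$ the image of $J$ in the stable stem $\pi_k^s$ is $\pi_7^s \cdot \pi^s_{k-7}$, and it is zero for $k = 10$. There are elements $\eta \in \pi_1^s$, $\epsilon \in \pi_8^s$ and $\mu \in \pi_9^s$ of order two with
\[ \pi_8^s/{\rm Im}(J) = \Z/2\{\epsilon\}, \quad \pi_9^s/{\rm Im}(J) = \Z/2\{\eta\epsilon, \mu\}, \quad \eta\mu \neq 0, \quad \eta^2\epsilon = 0. \]
The groups $\Theta_8$ and $\Theta_9$ have exponent two. They contain elements $\Sigma_\epsilon$ and $\Sigma_\mu$ with the same images in $\pi_*(G/O)$ as $\epsilon$ and $\mu$. Finally $\Theta_{10} \cong \pi_{10}(G/O) \cong \pi_{10}^s$. Composing in $\pi_*(PL/O)$, we therefore have $\Sigma_\mu \eta = \Sigma$ and $\Sigma_\epsilon \eta^2 = 0$.

That a rotation can change a smoothing by an $\eta$-multiple is classical, see \cite{Le}. The $\eta$-terms in the action of linear maps on smoothings of tori are studied in \cite{BKKT}. We arrange for these two effects to cancel except on the top cell.

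\begin{proof}[Proof of Theorem \ref{thm10}]
\emph{Step 1: the smoothing.} Let $L = L^7(95)$, $M = L \times T^3$ and $B = S^7 \wedge T^3_+$. The circle acts on $L$ by $R(z) = {\rm diag}(z,1,1,1)$. Collapsing the complement of an invariant disc about a fixed point gives a map $M \to B$, along which we pull back classes without changing their names.

Let $u \in \pi^7(B)$ and $t_1, t_2, t_3 \in \pi^1(T^3_+)$ be the stable cohomotopy classes of the projections, and note that $t_i^2 = 0$. The monomials $ut_I$, for $I \subset \{1,2,3\}$, split $B$ as a wedge of spheres. Hence $[B, PL/O] = \bigoplus_I ut_I \cdot \Theta_{7+|I|}$. As $B$ is $6$-connected and $10$-dimensional, its self-maps are in the stable range. They act on this group through their effect on the classes $ut_I$. Put
\[ \alpha = ut_3 \cdot \Sigma_\epsilon + ut_2t_3 \cdot \Sigma_\mu + ut_1t_2 \cdot \Sigma_\epsilon\eta, \qquad \beta = \alpha + ut_1t_2t_3 \cdot \Sigma, \]
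so that $M_\beta = M_\alpha \sharp \Sigma$. The orientation preserving diffeomorphisms
\[ \gamma(x, z_1, z_2, z_3) = (R(z_1)x, z_1, z_2, z_3), \qquad \psi(x, z_1, z_2, z_3) = (x, z_1, z_2z_3, z_3) \]
of $M$ descend to $B$. At the fixed point $R$ generates $\pi_1(SO(7))$, so $\gamma^*u = u(1 + \eta t_1)$. The Hopf construction on the multiplication of $S^1$ is $\eta$, so $\psi^*t_2 = t_2 + t_3 + \eta t_2t_3$. Both maps fix the remaining generators. Therefore
\begin{align*}
\gamma^*\alpha &= \alpha + ut_1t_3 \cdot \Sigma_\epsilon\eta + ut_1t_2t_3 \cdot \Sigma_\mu\eta, \\
\psi^*\alpha &= \alpha + ut_1t_3 \cdot \Sigma_\epsilon\eta + ut_1t_2t_3 \cdot \Sigma_\epsilon\eta^2.
\end{align*}
It follows that $\gamma^*\alpha = \psi^*\beta$. So $\varphi = \gamma \circ \psi^{-1}$ satisfies $\varphi^*\alpha = \beta$, and $N_0 = M_\alpha$ is orientation preserving diffeomorphic to $N_0 \sharp \Sigma$.

\emph{Step 2: the $h$-cobordism.} Let $e_1, e_2, e_3$ be the standard basis of $H_1(T^3)$. By Lemma \ref{product} and Proposition \ref{marking} there is an $h$-cobordism $(W; M, M')$ such that every homeomorphism of $M'$ fixes $e_3$ modulo $2$. Put $N = M'_\alpha$. Then $N$ is smoothly $h$-cobordant to $N_0$, and by Lemma \ref{transport} also to $M'_\beta = N \sharp \Sigma$.

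Suppose that $M'_\alpha$ and $M'_\beta$ are diffeomorphic. Let $X = S^7 \times T^3$ be the cover of $M$ from Lemma \ref{cover}. Pulling back to $X$ multiplies $u$ and each $t_i$ by $95$. As all our coefficients have order two, $\alpha$ and $\beta$ are given on $X$ by the same formulae as on $M$. Lemma \ref{cover} now gives a diffeomorphism $f : X_\alpha \to X_\beta$ whose action $A$ on $\pi_1(X) = \Z^3$ satisfies
\begin{equation} \label{e3}
Ae_3 \equiv e_3 \bmod 2.
\end{equation}

\emph{Step 3: framed bordism.} Regard $e_i$ also as the reduced class in $\pi_1^s(T^3_+)$ carried by the $i$th circle. The Pontrjagin ring $\pi_*^s(T^3_+)$ is free over $\pi_*^s$ on the monomials $e_I$, and $e_i^2 = \eta e_i$. Let $\mathcal{J} \subset \pi_{10}^s(T^3_+)$ consist of the elements with all coefficients in ${\rm Im}(J)$. It equals $\pi_7^s \cdot \pi_3^s(T^3_+)$, so it is preserved by self-maps of $T^3$. Put
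\[ y = \epsilon\, e_1e_2 + \mu\, e_1 + \eta\epsilon\, e_3. \]
We claim that, as the stable framing of $X_\alpha$ varies, the projection $q : X_\alpha \to T^3$ represents exactly the classes
\begin{equation} \label{framed}
y + g_1(\eta\epsilon\, e_2 + \eta\mu) + g_2\, \eta\epsilon\, e_1 \ \bmod \mathcal{J}, \qquad g_1, g_2 \in \Z/2,
\end{equation}
and that for $X_\beta$ one obtains the same classes with $\eta\mu$ added.

Let $[X] \in \pi_{10}^s(X_+)$ be given by the product of the bounding framings of the four sphere factors. By Atiyah duality a framing of $X_\alpha$ gives a class $[X] \cap w$, where $w$ is a unit of $\pi^0(X_+)$, that is, an element of $[X, G]$. The units which occur are the lifts of the image of $\alpha$ in $[X, G/O]$; see \cite[\S 2]{MTW}. Sign conventions do not matter, since $\alpha$ has order two. One lift is $1 + ub$, where $b = \epsilon t_3 + \mu t_2t_3 + \eta\epsilon t_1t_2$. As $[X, SO] = [T^3, SO] \oplus [B, SO]$ and $u^2 = 0$, the general lift is
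\[ w = \pm J(\xi)(1 + u(b + j)), \]
where $\xi \in [T^3, SO]$ and $j \in \pi^{-7}(T^3_+)$ has coefficients in ${\rm Im}(J)$. The framed sphere $S^7$ bounds, so
\[ q_*([X] \cap w) = \pm\, e_1e_2e_3 \cap J(\xi)(b + j). \]
The term involving $j$ lies in $\mathcal{J}$. We have $J(\xi) = 1 + \eta\sum g_it_i + \cdots$, where the $g_i \in \Z/2$ are arbitrary and the omitted terms are multiples of $\eta^2t_it_k$ and of $t_1t_2t_3$. Since $\eta^2\epsilon = 0$,
\[ J(\xi)b = b + g_1(\eta\epsilon\, t_1t_3 + \eta\mu\, t_1t_2t_3) + g_2\,\eta\epsilon\, t_2t_3. \]
Capping with $e_1e_2e_3$ sends $t_I$ to the complementary monomial, up to sign, and (\ref{framed}) follows. For $X_\beta$ we replace $b$ by $b + \eta\mu\, t_1t_2t_3$. This proves the claim.

Choose a framing of $X_\alpha$ with class $y$ and transport it along $f$. Since $q \circ f \simeq A \circ q$, there are $g_1$ and $g_2$ with
\begin{equation} \label{compare}
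\epsilon\,(Ae_1)(Ae_2) + \mu\, Ae_1 + \eta\epsilon\, Ae_3 \equiv y + \eta\mu + g_1(\eta\epsilon\, e_2 + \eta\mu) + g_2\,\eta\epsilon\, e_1 \ \bmod \mathcal{J}.
\end{equation}
The terms $\mu e_i$ show that $Ae_1 \equiv e_1$ mod $2$. The terms $\epsilon e_ie_k$ then show that $Ae_2 \equiv e_2 + ae_1$ mod $2$ for some $a$. Using (\ref{e3}) and $e_1^2 = \eta e_1$, the left side of (\ref{compare}) becomes $y + a\,\eta\epsilon\, e_1$. The coefficient of $e_2$ now gives $g_1 = 0$, and the constant term gives $\eta\mu = 0$. This is a contradiction.
\end{proof}

\section{Preliminaries on smoothings and torsion} \label{prelimsec}
Let $Cat = PL$ or $Top$, and let $Y$ be a smooth manifold of dimension at least $5$, or at least $6$ if it has boundary. By \cite{HM} and \cite[Essays I and IV]{KS}, the concordance classes of smoothings of the underlying $Cat$ manifold correspond bijectively to $[Y, Cat/O]$. Concordant smoothings are diffeomorphic by a map homotopic to the identity. We write $Y_\alpha$ for the smoothing given by $\alpha$. The correspondence has a relative version. It is compatible with restriction to the boundary and to open subsets, with pulling back along smooth covering maps, and with products with a smooth manifold. The space $PL/O$ is $6$-connected with $\pi_k(PL/O) = \Theta_k$ for $k \geq 7$, and $[Y, Top/O] = H^3(Y; \Z/2)$ when $\dim Y \leq 6$.

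If $(W; M, M')$ is a smooth $h$-cobordism, we use the inclusions into $W$ to identify the homotopy invariants of $M$ and $M'$. A class $\alpha \in [M, Cat/O]$ then gives a smooth $h$-cobordism $(W_\alpha; M_\alpha, M'_\alpha)$. Note that a diffeomorphism $M'_\alpha \to M'_\beta$ is in particular a homeomorphism of $M'$.

\begin{Lemma} \label{transport}
If $\varphi$ is a diffeomorphism of $M$, then $M'_\alpha$ and $M'_{\varphi^*\alpha}$ are $Cat$ isomorphic and smoothly $h$-cobordant.
\end{Lemma}

\begin{proof}
Both have underlying $Cat$ manifold $M'$. Glue $W_{\varphi^*\alpha}$ to $W_\alpha$ along the diffeomorphism $\varphi : M_{\varphi^*\alpha} \to M_\alpha$.
\end{proof}

\begin{Lemma} \label{cover}
Let $M = L^{2d-1}(m) \times T^r$ and let $X = S^{2d-1} \times T^r$ be the cover with fundamental group $m\Z^r \cong \Z^r$. If a diffeomorphism $M'_\alpha \to M'_\beta$ induces $A$ on $\pi_1(M)/C_m = \Z^r$, then there is a diffeomorphism $X_\alpha \to X_\beta$ inducing $A$ on $\pi_1(X)$.
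\end{Lemma}

\begin{proof}
The subgroup $m\Z^r$ consists of the $m$th powers in $C_m \times \Z^r$. It is therefore characteristic, and the diffeomorphism lifts. The lifted $h$-cobordisms are products because $\Wh(\Z^r) = 0$ by \cite{BHS}.
\end{proof}

We turn to torsion, for which we refer to \cite{Mi2}. Let $Y$ be a finite complex with fundamental group $\pi$, and let $\rho : \Z[\pi] \to R$ be a map of rings with involution, with $R$ commutative. We call $Y$ \emph{$\rho$-acyclic} if $H_*(Y; R) = 0$. Its Reidemeister torsion $\Delta_\rho(Y) \in K_1(R)/\pm\rho(\pi)$ is then defined. It satisfies the usual sum formula for unions, and it is a homeomorphism invariant by \cite{Ch}. If $(W; M, M')$ is an orientable $h$-cobordism with $\dim M = n$ and $\tau(W, M) = \tau$, then $\tau(W, M') = (-1)^n\bar\tau$ by \cite[\S 10]{Mi2}. So if $M$ is $\rho$-acyclic then, in additive notation,
\begin{equation} \label{duality}
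\Delta_\rho(M') = \Delta_\rho(M) + \rho(\tau) - (-1)^n\overline{\rho(\tau)}.
\end{equation}
When $R = \C$ and $\rho$ is a unitary character, $|\Delta_\rho|$ is a well-defined positive number.

We shall also use a component of the torsion with values in a class group. Torsions of this kind were used to construct $h$-cobordisms in \cite{FH} and \cite{NNP}. Suppose that
\begin{equation} \label{setting}
\pi = C_m \times \Lambda, \quad m \in \{71, 95, 577\}, \quad H_1(\Lambda) \text{ has no odd torsion.}
\end{equation}
Let $F = H_1(\pi)/\text{torsion}$, let $\zeta$ be a primitive $m$th root of unity and put $D = \Z[\zeta, (1-\zeta)^{-1}]$. The element $1 - \zeta$ is either prime or a unit in $\Z[\zeta]$. Hence the Dedekind domain $D$ has the same class group $\Cl_m$ as $\Z[\zeta]$. Let $\rho : \Z[\pi] \to D[F]$ send a generator of $C_m$ to $\zeta$ and project $\Lambda$ to $F$. As $D$ is regular, \cite{BHS} gives
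\[ K_1(D[F]) \cong K_1(D) \oplus (K_0(D) \otimes F), \]
where $[P] \otimes t$ is the class of multiplication by $t$ on $P[F]$. For a $\rho$-acyclic complex $Y$ we define
\[ \kappa(Y) \in \widetilde K_0(D) \otimes F = \Cl_m \otimes F \]
to be the image of $\Delta_\rho(Y)$. The same definition applies to complexes mapping to $Y$.

\begin{Lemma} \label{product}
Let $K$ be a circle or a lens space and let $Z$ be a finite complex. Suppose that $\rho$ maps $\pi_1(K)$ onto $\langle \zeta \rangle$ and maps $\pi_1(Z)$ into $F$. Then $K \times Z$ is $\rho$-acyclic and $\kappa(K \times Z) = 0$.
\end{Lemma}

\begin{proof}
The complex $C_*(K; D)$ is acyclic because $1 - \zeta^a$ is a unit for $a$ prime to $m$. Filter $C_*(K \times Z; D[F])$ by the skeleta of $Z$. The quotients are sums of shifted copies of $C_*(K; D) \otimes_D D[F]$. So the complex is acyclic and its torsion comes from $K_1(D)$.
\end{proof}

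The next proposition lets us mark a homology class by means of an $h$-cobordism.

\begin{Proposition} \label{marking}
Let $(m, \ell)$ be $(71, 7)$ or $(95, 2)$ if $n$ is even, and $(577, 7)$ if $n$ is odd. Let $M$ be a closed orientable smooth $n$-manifold, $n \geq 5$, with fundamental group as in (\ref{setting}). Suppose that $M$ is $\rho$-acyclic with $\kappa(M) = 0$, and let $t \in F$ be primitive. Then there is a smooth $h$-cobordism $(W; M, M')$ such that every homeomorphism $f$ of $M'$ satisfies
\[ f_*t \equiv at \ \bmod \ell F \]
for some integer $a$ prime to $\ell$.
\end{Proposition}

\begin{proof}
By Proposition \ref{classes} there is $c \in \Cl_m$ such that the order of $d = c - (-1)^n\bar c$ is divisible by $\ell$. The map $\widetilde K_0(\Z[C_m]) \to \Cl_m$ is onto by \cite{Sw}, so $c$ comes from a projective $\Z[C_m]$-module $P$. Lift $t$ to $\tilde t \in \Lambda$. Multiplication by $\tilde t$ on $P[\tilde t^{\pm 1}]$ defines an element of $\Wh(C_m \times \langle \tilde t \rangle)$, and we let $\tau$ be its image in $\Wh(\pi)$.

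The component of $\rho(\tau)$ in $\Cl_m \otimes F$ is $c \otimes t$. The conjugate dual of this automorphism is multiplication by $t^{-1}$ on a module of class $-\bar c$. So the component of $\overline{\rho(\tau)}$ is $\bar c \otimes t$. If $W$ has torsion $\tau$, then (\ref{duality}) gives $\kappa(M') = d \otimes t$.

A homeomorphism $f$ of $M'$ induces an automorphism of $C_m \times F$, the quotient of $H_1(\pi)$ by its $2$-primary torsion. Hence $\rho \circ f_* = \theta \circ \rho$ for an automorphism $\theta$ of $D[F]$. This restricts to a Galois automorphism $g$ on $D$ and sends each $x \in F$ to $f_*x$ times a power of $\zeta$. These powers of $\zeta$ affect only the summand $K_1(D)$, so $\theta$ induces $g \otimes f_*$ on $\Cl_m \otimes F$. By the topological invariance of torsion,
\[ g(d) \otimes f_*t = d \otimes t. \]
Extend $t$ to a basis of $F$. The coefficients of $f_*t$ on the other basis elements annihilate $g(d)$, so they are divisible by $\ell$. As $f_*t$ is primitive, its coefficient on $t$ is prime to $\ell$.
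\end{proof}

\section{The proofs of Theorems \ref{thmTop} and \ref{thmPL}} \label{proofsec}
We first recall the exotic smoothing of $\RP^5$. A $Pin^+$ structure on a manifold $Z$ is equivalent to a spin structure on $TZ \oplus 3\det(TZ)$. We have $\Omega_4^{Pin^+} \cong \Z/16$, generated by $\RP^4$, and changing a $Pin^+$ structure by $w_1$ negates its bordism class \cite{KT}.

Let $Y$ be a smooth manifold homotopy equivalent to $L^5(2m)$ with $m$ odd, and let $\lambda$ be its non-trivial real line bundle. Then $TY \oplus 2\lambda$ admits a spin structure. This induces a $Pin^+$ structure on the zero set of a generic section of $\lambda$. Changing the orientation or the spin structure changes at most the sign of its bordism class, so we obtain an invariant
\[ P(Y) \in (\Z/16)/\pm. \]
We have $P(\RP^5) = \pm 1$, and there is a smooth manifold homeomorphic to $\RP^5$ with $P = \pm 7$; see \cite[\S 3]{HS}. This manifold must be given by the non-zero element of $[\RP^5, Top/O] = \Z/2$.

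\begin{Lemma} \label{pin}
Let $L = L^5(2m)$ with $m$ odd, and let $a$ be the non-zero element of $[L, Top/O] = \Z/2$. Then $P(L_a) \neq P(L)$.
\end{Lemma}

\begin{proof}
The $Pin^+$ bordism groups of a point are $2$-groups, so $\Omega_4^{Pin^+}(BC_m) = \Omega_4^{Pin^+}$. Passing to the $m$-fold cyclic cover therefore multiplies $P$ by $m$. The cover $\RP^5 \to L$ induces an isomorphism on $H^3(-; \Z/2)$, so $mP(L) = \pm 1$ and $mP(L_a) = \pm 7$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmTop}]
Put $r = n - 5$ and $k = 2s$. Let $m = 5$ if $n = 5$, $m = 71$ if $n$ is even and $m = 577$ otherwise. Let $L = L^5(2m)$ and $Q = L \times T^r$, so that $\pi_1(Q) = C_m \times H$ with $H = C_2 \times \Z^r$. Choose a tube $S^1 \times D^{n-1} \subset Q$ whose core generates $C_m$, and let $Q^\circ$ be the complement of its interior. Choose disjoint, equally oriented discs $D_1, \dots, D_k \subset S^{n-1}$. Gluing in $k$ copies of $Q^\circ$, all in the same way, we form
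\[ M = \Bigl( S^1 \times \bigl( S^{n-1} - \textstyle\bigcup_i {\rm int}\, D_i \bigr) \Bigr) \cup Q_1^\circ \cup \dots \cup Q_k^\circ. \]
Then $\pi_1(M) = C_m \times \Lambda$, where $\Lambda = H_1 * \dots * H_k$ is a free product of copies of $H$. By the disc theorem, every permutation of the pieces $Q_i^\circ$ extends to an orientation preserving diffeomorphism of $M$.

The subgroup $C_m$ consists of the elements of odd order, so a self-equivalence $f$ of $M$ induces an automorphism of $\Lambda$. The group $H$ is freely indecomposable and not infinite cyclic. By the Kurosh subgroup theorem there is a permutation $\sigma_f$ such that $f_*H_i$ is conjugate to $H_{\sigma_f(i)}$. Put $S = \{1, \dots, s\}$.

\begin{Lemma} \label{markS}
There is a smooth $h$-cobordism $(W; M, M')$ such that $\sigma_f(S) = S$ for every homeomorphism $f$ of $M'$.
\end{Lemma}

\begin{proof}
Suppose first that $n \geq 6$. Lemma \ref{product} applies to $Q$, to the tube, to its boundary and to the central piece of $M$. By the Mayer--Vietoris sequence and the sum formula, $Q^\circ$ and then $M$ are $\rho$-acyclic with $\kappa = 0$. We have $F = \bigoplus F_i$, where $F_i \cong \Z^r$ is the image of $H_i$, and $f_*F_i = F_{\sigma_f(i)}$. Choose primitive elements $x_i \in F_i$ and apply Proposition \ref{marking} to $t = \sum_{i \in S} x_i$. Modulo $7$, the non-zero components of $t$ are indexed by $S$ and those of $f_*t$ by $\sigma_f(S)$. So these two sets agree.

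Now let $n = 5$. The unit groups of $\Z[C_5 \times C_2]$ and $\Z[C_5]$ have ranks $2$ and $1$. So there is a unit $v \in \Z[C_5 \times C_2]$ of infinite order which maps to $1 \in \Z[C_5]$. By Kronecker's theorem some character sends $v$ to a number of modulus other than $1$. This character is non-trivial on $C_2$ by the choice of $v$, and it is non-trivial on $C_5$ because $\Z^\times = \{\pm 1\}$. Let $v_i$ be the copy of $v$ in $\Z[C_5 \times H_i]$, and let $W$ have torsion $\nu\sum_{i \in S} v_i$ for a positive integer $\nu$.

For a non-trivial character $\chi$ of $C_5$, let $\rho_{\chi,i}$ be the character of $\pi_1(M)$ which is $\chi$ on $C_5$, non-trivial on $H_i$ and trivial on the other $H_j$. The Mayer--Vietoris sequence again shows that $M$ is $\rho_{\chi,i}$-acyclic. Put
\[ \delta_i = \max_\chi \bigl| \log |\Delta_{\rho_{\chi,i}}(M')| \bigr|. \]
Topological invariance gives $\delta_{\sigma_f(i)} = \delta_i$. Since $\rho_{\chi,i}(v_j) = 1$ for $j \neq i$, formula (\ref{duality}) shows that $\delta_i$ is independent of $\nu$ for $i \notin S$ and tends to infinity with $\nu$ for $i \in S$. Any sufficiently large $\nu$ will do.
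\end{proof}

Pull the class $a$ of Lemma \ref{pin} back to $Q$, and represent it by a map which is constant on the tube. For $E \subset \{1, \dots, k\}$ let $\alpha_E : M \to Top/O$ be this map on $Q_i^\circ$ for $i \in E$, and constant elsewhere. Write $M_E$ and $M'_E$ for the resulting smoothings. Thus $M_E$ is built like $M$ from manifolds $Q_i$, where $Q_i = L_a \times T^r$ for $i \in E$ and $Q_i = L \times T^r$ otherwise.

\begin{Lemma} \label{markE}
If $f : M'_E \to M'_{E'}$ is a $PL$ homeomorphism, then $\sigma_f(E) = E'$.
\end{Lemma}

\begin{proof}
Take $B\Lambda$ to be the wedge of $k$ copies of $\RP^\infty \times T^r$. Let $\lambda$ be the line bundle on it which is pulled back from the tautological bundle on each $\RP^\infty$. In the $i$th summand let $Z_i$ be the product of a hyperplane of $\RP^\infty$ with a point of $T^r$, chosen to miss the base point. Its normal bundle is $\lambda \oplus \R^r$.

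Consider a closed $n$-manifold $Y$ with a map $g : Y \to B\Lambda$ and a spin structure $\omega$ on $TY \oplus 2g^*\lambda$. The transverse inverse image of $Z_i$ is a $Pin^+$ $4$-manifold, and so defines a bordism invariant $P_i(Y, g, \omega) \in \Z/16$. It is equally defined for $PL$ manifolds, by $PL$ transversality and the $6$-connectivity of $PL/O$.

Let $g_0 : M \to B\Lambda$ induce the projection to $\Lambda$. The bundle $TM \oplus 2g_0^*\lambda$ is spin. Indeed, use the same spin structure on $TQ \oplus 2\lambda$ for each piece. The resulting structures on the manifolds $S^1 \times \partial D_i$ then agree in the circle direction, so they extend over the central piece. As Stiefel--Whitney classes are homotopy invariant, the corresponding bundle over each $M'_E$ is also spin.

Now let $g : M'_E \to B\Lambda$ induce the projection followed by an automorphism of $\Lambda$ which takes $H_j$ to a conjugate of $H_i$. We claim that for every $\omega$,
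\begin{equation} \label{Pi}
\pm P_i(M'_E, g, \omega) = \begin{cases} P(L_a) & \text{if } j \in E, \\ P(L) & \text{if } j \notin E. \end{cases}
\end{equation}
The pair $(g, \omega)$ extends over the $h$-cobordism, so we may replace $M'_E$ by $M_E$. Undoing the gluings gives a bordism from $M_E$ to $Q_1 \sqcup \dots \sqcup Q_k \sqcup (S^1 \times S^{n-1})$. It is obtained from $M_E$ by attaching handles of index $n-1$ and $n$. As $n - 1 \geq 4$, the pair $(g, \omega)$ extends over this bordism too.

On $S^1 \times S^{n-1}$ the map $g$ is null-homotopic. On $Q_l$ for $l \neq j$ it is homotopic into a summand other than the $i$th. So only $Q_j$ contributes to $P_i$. There $g$ is homotopic to a map into the $i$th summand whose $T^r$-component is the projection followed by a linear automorphism. The inverse image of a point of $T^r$ is therefore $L_a$ or $L$, and $g^*\lambda$ restricts to the non-trivial line bundle on it. This proves (\ref{Pi}).

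Finally, choose $\omega$ for $(M'_{E'}, g_0)$. Then $P_i(M'_{E'}, g_0, \omega) = P_i(M'_E, g_0 \circ f, f^*\omega)$. By (\ref{Pi}) and Lemma \ref{pin}, $i \in E'$ if and only if $\sigma_f^{-1}(i) \in E$.
\end{proof}

To finish the proof of Theorem \ref{thmTop}, put $E_j = \{j+1, \dots, j+s\}$ and $N_j = M'_{E_j}$ for $0 \leq j \leq s$. The classes $\alpha_{E_j}$ are related by diffeomorphisms of $M$ which permute the pieces. By Lemma \ref{transport} the $N_j$ are homeomorphic and smoothly $h$-cobordant. If $N_i$ and $N_j$ are $PL$ homeomorphic, then Lemmas \ref{markS} and \ref{markE} give $|E_i \cap S| = |E_j \cap S|$. That is, $s - i = s - j$.
\end{proof}

For Theorem \ref{thmPL} we cut along infinite cyclic covers, a technique familiar from the classification of homotopy tori \cite{HSh}. For a direct summand $U \subset \Z^r$ let $T_U \subset T^r$ be the corresponding subtorus.

\begin{Lemma} \label{descent}
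Let $\alpha, \beta \in [S^5 \times T^r, PL/O]$ and suppose that a diffeomorphism $(S^5 \times T^r)_\alpha \to (S^5 \times T^r)_\beta$ induces $A$ on $\Z^r$. Then for every direct summand $U$ of rank at least two there is a diffeomorphism $(S^5 \times T_U)_\alpha \to (S^5 \times T_{AU})_\beta$ inducing $A|_U$.
\end{Lemma}

\begin{proof}
By induction we may assume that $U$ has rank $r - 1$. Put $Y = (S^5 \times T_U)_\alpha$ and $Y' = (S^5 \times T_{AU})_\beta$. The infinite cyclic covers with fundamental groups $U$ and $AU$ are $Y \times \R$ and $Y' \times \R$, since the classes of their smoothings are pulled back from the first factors. So the diffeomorphism lifts to $Y \times \R \cong Y' \times \R$. The region between the image of $Y \times \{0\}$ and a distant slice $Y' \times \{x\}$ is an $h$-cobordism. It is a product because $\Wh(U) = 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmPL}]
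The case $n = 7$ is Theorem \ref{thm7}. For $n \geq 8$ put $r = n - 5 \geq 3$ and $M = L^5(m) \times T^r$, where $m = 71$ if $n$ is even and $m = 577$ if $n$ is odd. Let $e_1, \dots, e_r$ be the standard basis of $\Z^r$, with dual basis $t_1, \dots, t_r$. Choose $\Sigma \in \Theta_7$ of order $7$ and let $\alpha_{ij}$ be the composite
\[ M \longrightarrow L^5(m) \times T^2 \longrightarrow S^7 \stackrel{\Sigma}{\longrightarrow} PL/O. \]
Here the first map retains the $i$th and $j$th circles and the second has degree one. The orientation preserving diffeomorphism $\varphi$ given by $(z_2, z_3) \mapsto (z_3, z_2^{-1})$ satisfies $\varphi^*\alpha_{12} = \alpha_{13}$.

By Lemma \ref{product} we may apply Proposition \ref{marking} with $t = e_3$, obtaining $(W; M, M')$. By Lemma \ref{transport} the manifolds $M'_{\alpha_{12}}$ and $M'_{\alpha_{13}}$ are $PL$ homeomorphic and smoothly $h$-cobordant. Suppose that they are diffeomorphic. Then Lemma \ref{cover} gives a diffeomorphism $(S^5 \times T^r)_{\alpha_{12}} \to (S^5 \times T^r)_{\alpha_{13}}$ which induces a matrix $A$ with
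\[ Ae_3 \equiv ae_3 \bmod 7, \qquad a \not\equiv 0 \bmod 7. \]

If $U$ is a summand with basis $x, y$, then computing the degree of $S^5 \times T_U \to S^7$ gives
\[ (S^5 \times T_U)_{\alpha_{ij}} = (S^5 \times T^2) \,\sharp\, m^3(t_i \wedge t_j)(x, y)\,\Sigma. \]
The groups $H^3$ and $H^4$ of $S^5 \times T^2$ vanish, so Milnor's invariant in $\Z/7$ is defined for these manifolds \cite{Mi1}. It is additive under connected sum, changes sign with the orientation, vanishes on $S^5 \times T^2$ and is non-zero on $\Sigma$. As $m$ is prime to $7$, the manifold above is diffeomorphic to $S^5 \times T^2$ exactly when $(t_i \wedge t_j)(x, y) \equiv 0$ mod $7$.

The form $t_1 \wedge t_2$ vanishes on $U = \langle e_3, e_j \rangle$ for every $j \neq 3$. Lemma \ref{descent} therefore gives $(t_1 \wedge t_3)(Ae_3, Ae_j) \equiv 0$ mod $7$ for all $j$. The vectors $Ae_j$ span $\Z^r$, so $(t_1 \wedge t_3)(ae_3, e_1) \equiv 0$ mod $7$. This number is $-a$, and we have a contradiction.
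\end{proof}

\section{Three cyclotomic class groups} \label{numsec}
It remains to find the ideal classes used in Proposition \ref{marking}. A bar denotes complex conjugation.

\begin{Proposition} \label{classes}
There are classes $c \in \Cl_{71}$, $c' \in \Cl_{577}$ and $c'' \in \Cl_{95}$ such that $c - \bar c$ and $c' + \bar c'$ have order divisible by $7$, and $c'' - \bar c''$ has even order.
\end{Proposition}

\begin{proof}
For $m = 71$, $577$ and $95$, the field $\Q(\zeta_m)$ contains the quadratic field
\[ K = \Q(\sqrt{-71}), \quad \Q(\sqrt{577}) \quad \text{and} \quad \Q(\sqrt{-95}) \]
respectively. These have class numbers $7$, $7$ and $8$; see the tables in \cite{BS}. The last class group is cyclic by genus theory, since $95$ has two prime factors.

By class field theory, the cokernel of the norm $\mathrm{Nm} : \Cl_m \to \Cl(K)$ is the Galois group of the largest unramified extension of $K$ inside $\Q(\zeta_m)$. For prime $m$ this extension is trivial, because $m$ is totally ramified. For $m = 95$ it is abelian over $\Q$, so it lies in the genus field, which has degree two over $K$. We can therefore choose $c$, $c'$ and $c''$ with norms of orders $7$, $7$ and $4$.

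The norm commutes with complex conjugation, which acts on $\Cl(K)$ as $-1$ when $K$ is imaginary and trivially when $K$ is real. So the norms of $c - \bar c$, $c' + \bar c'$ and $c'' - \bar c''$ are $2\,\mathrm{Nm}(c)$, $2\,\mathrm{Nm}(c')$ and $2\,\mathrm{Nm}(c'')$. These have orders $7$, $7$ and $2$.
\end{proof}

\begin{thebibliography}{BKKT}
\small

\bibitem[Ad]{Ad} J. F. Adams, \emph{On the groups $J(X)$. IV}, Topology 5 (1966), 21--71.

\bibitem[BHS]{BHS} H. Bass, A. Heller and R. G. Swan, \emph{The Whitehead group of a polynomial extension}, Publ. Math. IH\'ES 22 (1964), 61--79.

\bibitem[BS]{BS} Z. I. Borevich and I. R. Shafarevich, \emph{Number theory}, Academic Press, 1966.

\bibitem[Br]{Br} G. Brumfiel, \emph{On the homotopy groups of $BPL$ and $PL/O$. II}, Topology 8 (1969), 305--311.

\bibitem[BKKT]{BKKT} M. Bustamante, M. Krannich, A. Kupers and B. Tshishiku, \emph{Mapping class groups of exotic tori and actions by $SL_d(\Z)$}, Trans. Amer. Math. Soc. Ser. B 11 (2024).

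\bibitem[Ch]{Ch} T. A. Chapman, \emph{Topological invariance of Whitehead torsion}, Amer. J. Math. 96 (1974), 488--497.

\bibitem[Do]{Do} S. K. Donaldson, \emph{Irrationality and the $h$-cobordism conjecture}, J. Differential Geom. 26 (1987), 141--168.

\bibitem[FH]{FH} F. T. Farrell and W.-C. Hsiang, \emph{$H$-cobordant manifolds are not necessarily homeomorphic}, Bull. Amer. Math. Soc. 73 (1967), 741--744.

\bibitem[Fr]{Fr} M. Frame, \emph{On the inertia groups of $h$-cobordant manifolds}, Proc. Amer. Math. Soc. 90 (1984), 433--439.

\bibitem[HS]{HS} I. Hambleton and Y. Su, \emph{On certain $5$-manifolds with fundamental group of order $2$}, Q. J. Math. 64 (2013), 149--175.

\bibitem[HJ]{HJ} J.-C. Hausmann and B. Jahren, \emph{A simplification problem in manifold theory}, Enseign. Math. 64 (2018), 207--248. Numbering as in arXiv:1802.03186.

\bibitem[HM]{HM} M. W. Hirsch and B. Mazur, \emph{Smoothings of piecewise linear manifolds}, Ann. of Math. Studies 80, Princeton, 1974.

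\bibitem[HSh]{HSh} W.-C. Hsiang and J. L. Shaneson, \emph{Fake tori}, in: Topology of Manifolds, Markham, 1970, 18--51.

\bibitem[JK1]{JK1} B. Jahren and S. Kwasik, \emph{How different can $h$-cobordant manifolds be?}, Bull. London Math. Soc. 47 (2015); arXiv:1209.2644.

\bibitem[JK2]{JK2} B. Jahren and S. Kwasik, \emph{Whitehead torsion of inertial $h$-cobordisms}, Topology Appl. 249 (2018). Numbering as in arXiv:1711.04546.

\bibitem[KM]{KM} M. A. Kervaire and J. W. Milnor, \emph{Groups of homotopy spheres. I}, Ann. of Math. 77 (1963), 504--537.

\bibitem[KS]{KS} R. C. Kirby and L. C. Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Studies 88, Princeton, 1977.

\bibitem[KT]{KT} R. C. Kirby and L. R. Taylor, \emph{Pin structures on low-dimensional manifolds}, in: Geometry of low-dimensional manifolds 2, London Math. Soc. Lecture Note Ser. 151, 1990, 177--242.

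\bibitem[Le]{Le} J. Levine, \emph{Inertia groups of manifolds and diffeomorphisms of spheres}, Amer. J. Math. 92 (1970), 243--258.

\bibitem[MTW]{MTW} I. Madsen, L. R. Taylor and B. Williams, \emph{Tangential homotopy equivalences}, Comment. Math. Helv. 55 (1980), 445--484.

\bibitem[Mi1]{Mi1} J. W. Milnor, \emph{On manifolds homeomorphic to the $7$-sphere}, Ann. of Math. 64 (1956), 399--405.

\bibitem[Mi2]{Mi2} J. W. Milnor, \emph{Whitehead torsion}, Bull. Amer. Math. Soc. 72 (1966), 358--426.

\bibitem[NNP]{NNP} Cs. Nagy, J. Nicholson and M. Powell, \emph{Simple homotopy types of even dimensional manifolds}, arXiv:2312.00322.

\bibitem[Sw]{Sw} R. G. Swan, \emph{The Grothendieck ring of a finite group}, Topology 2 (1963), 85--110.

\bibitem[To]{To} H. Toda, \emph{Composition methods in homotopy groups of spheres}, Ann. of Math. Studies 49, Princeton, 1962.

\end{thebibliography}

\end{document}
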